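\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of algebraic tangent cones]{Uniqueness of algebraic tangent cones of K\"ahler limit spaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a noncollapsed limit of polarized K\"ahler manifolds whose Ricci curvature is only bounded from below. The metric tangent cones at a point of $Z$ need not be unique. We show that they all have the same holomorphic spectrum and are degenerations of a single normal affine cone, which is defined by a valuation. This valuation and the volume density are determined by the singularity of the volume measure through a minimization principle.
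\end{abstract}

\maketitle

\section{Introduction}

A singular point of a limit space is studied by blowing it up, and the first question is how much of the blow-up depends on the chosen scales. Suppose that
$$(M_l,g_l)\stackrel{GH}{\longrightarrow}(Z,d),$$
where the manifolds $M_l$ are noncollapsed and have Ricci curvature bounded below. By Cheeger-Colding \cite{CC}, every tangent cone of $Z$ is a metric cone. When the $M_l$ are Einstein and one tangent cone at $p$ has a smooth link, that cone is the only one, by Cheeger-Tian \cite{CT} and Colding-Minicozzi \cite{CM}. Under a lower Ricci bound alone uniqueness fails \cite{Pe,CoN}.

For polarized K\"ahler-Einstein manifolds, Donaldson-Sun \cite{DS2} proved uniqueness with no assumption on the link. Their proof has two steps. The first shows that all tangent cones at $p$ have the same holomorphic spectrum, that is, the same degrees of homogeneous holomorphic functions. This yields a valuation on the local ring and an affine cone $W$ which degenerates to every tangent cone. The second step shows that only one degeneration of $W$ can occur. Li-Xu \cite{LX} and Li-Wang-Xu \cite{LWX} proved that both steps depend only on the germ of the variety. The theory was extended by Fu \cite{Fu} to K\"ahler-Einstein metrics on varieties with crepant singularities, and by Karmakar \cite{Ka} to conical metrics with rational coefficients. In \cite{DS2} and \cite{Fu} the first step rests on arithmetic: the spectrum of a Ricci flat cone consists of algebraic numbers, so it cannot vary continuously.

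In this paper we drop the Einstein condition. We call $Z$ a \emph{polarized limit space} if it is the limit of closed polarized K\"ahler manifolds of dimension $n$ with $\Ric\geq-\omega$, diameter bounded above and volume bounded below. Liu-Sz\'ekelyhidi \cite{LS1,LS2} proved that $Z$ is a normal projective variety and that each tangent cone is a normal affine variety. The arithmetic argument is now unavailable, since the spectrum of a cone such as $\mathbb C_{\beta_1}\times\mathbb C_{\beta_2}$ varies continuously with the cone angles, even at fixed volume. Moreover, Karmakar \cite{Ka} has constructed a polarized limit space with non-isometric tangent cones at one point, so the full theory cannot hold. Our main result is that its first step always holds.

\begin{theorem}\label{main1}
Let $Z$ be a polarized limit space and let $p\in Z$.
\begin{enumerate}
\item All tangent cones at $p$ have the same holomorphic spectrum, counted with multiplicity.
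\item For every nonzero $f\in\cO_{Z,p}$ the limit
$$v_p(f)=\lim_{r\to0}\frac{\log\sup_{B(p,r)}|f|}{\log r}$$
exists and is finite, and $v_p$ is a valuation.
\item The graded ring of $v_p$ is finitely generated and defines a normal affine variety $W_p$. Every tangent cone at $p$ is a flat equivariant degeneration of $W_p$.
\end{enumerate}
\end{theorem}

We call $W_p$ the \emph{algebraic tangent cone}. Our second result says that it can be found without knowing the metric. Let $\mu$ be the Hausdorff measure of $Z$ and let
$$\Theta(p)=\lim_{r\to0}\frac{\mu(B(p,r))}{\pi^nr^{2n}/n!}$$
be the volume density. For an $\fm_p$-primary ideal $\fa=(b_1,\dots,b_N)$, let $e(\fa)$ be its multiplicity and put
$$c_\mu(\fa)=\sup\{c\geq0:\ |b|^{-2c}\text{ is $\mu$-integrable near }p\},\qquad |b|^2=\sum|b_j|^2 .$$
For a graded sequence $\fa_\bullet$ of such ideals, put $\mult(\fa_\bullet)=\lim_m n!\,m^{-n}\dim\cO_{Z,p}/\fa_m$.

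\begin{theorem}\label{main2}
Let $Z$ be a polarized limit space and let $p\in Z$. Then
\begin{equation}\label{formula}
n^n\,\Theta(p)=\inf_{\fa}\ c_\mu(\fa)^n\,e(\fa).
\end{equation}
Moreover, the ideals $I_m=\{v_p\geq m\}$ form the largest graded sequence $\fa_\bullet$ with
\begin{equation}\label{extremal}
m\,c_\mu(\fa_m)\leq n\ \text{ for all }m,\qquad \mult(\fa_\bullet)\leq\Theta(p).
\end{equation}
\end{theorem}

In particular $\Theta(p)$, $v_p$ and $W_p$ depend only on the germ $(Z,p)$ and the function $c_\mu$. They do not change if $\mu$ is multiplied by a factor which lies between $|z|^{\eps}$ and $|z|^{-\eps}$ near $p$ for every $\eps>0$, where $z$ is a local embedding centered at $p$.

Every integrable quasi-plurisubharmonic weight on a projective manifold comes from a polarized limit space. We therefore obtain a statement in which no metric appears.

\begin{theorem}\label{main3}
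Let $X$ be a projective manifold, let $\psi$ be a quasi-plurisubharmonic function with $e^{-\psi}$ integrable, and put $\mu=e^{-\psi}dV$. For $p\in X$, define $\Theta(p)$ by \eqref{formula}. Then there is a largest graded sequence satisfying \eqref{extremal}. It is the sequence of valuation ideals of a valuation whose graded ring is finitely generated and normal.
\end{theorem}

When $\psi$ is the weight of a klt boundary divisor, this is part of the stable degeneration theorem for the normalized volume of Li \cite{Li}, completed by Xu-Zhuang \cite{XZ1,XZ2}. Here $\psi$ need not have analytic singularities. For K\"ahler-Einstein limits, \eqref{formula} is due to Li-Xu \cite{LX} together with Liu \cite{Liu}.

\begin{remark}
By the example in \cite{Ka}, Theorem \ref{main1} cannot be improved to uniqueness up to isometry. We do not claim that the tangent cones are always isomorphic as varieties. Our argument compares a scale with much smaller ones, and it gives no information on tangent cones at infinity (cf. \cite{DZ}).
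\end{remark}

The proof of Theorem \ref{main1} replaces arithmetic by convexity. Since $\Ric$ is bounded below, Berndtsson's theorem \cite{Be1} applies to a path of weights joining a scale $r$ to a scale $s\ll r$. It shows that holomorphic functions cannot, on average, decay between these scales faster than their degrees at scale $r$ predict. A count of dimensions gives the opposite inequality. The two estimates match because the volume density is the same at all small scales, and this forces the bound for every single function. It follows that one tangent cone minimizes all degrees at once. A B\'ezout formula shows that its spectrum is isolated, and connectedness finishes the proof.

The use of Berndtsson's theorem along a ray of Bergman weights comes from the theory of K-stability \cite{Bm,BBJ,Fj,Zh}. Counting dimensions with determinants across many scales is familiar from the study of harmonic functions of polynomial growth \cite{CM0}. Once the spectrum is known to be rigid, we follow \cite{DS2}.

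\section{Preliminaries}

We normalize K\"ahler forms so that $\ddbar|z|^2=2\omega$ on $\mathbb C^n$. We fix a sequence $(M_l,L_l,\omega_l)$ converging to $Z$, and points $p_l\to p$. We write $\Theta=\Theta(p)$. The letter $K$ denotes a constant depending only on these data, unless stated otherwise.

The first group of results that we need is from \cite{LS1}.

\begin{proposition}\label{LS1} After passing to a subsequence of $M_l$, the following hold.
\begin{enumerate}
\item For a fixed $k$, the projective embeddings of $M_l$ by orthonormal bases of $H^0(M_l,L_l^k)$ converge to a homeomorphism of $Z$ onto a normal projective variety. Locally uniform limits of holomorphic functions on $M_l$ are holomorphic on $Z$.
\item For every $\eps>0$ there is $K(\eps)$ such that, for all small $r$, some $r'\in[r/K(\eps),r]$ has the following property. For infinitely many $l$ there is a smooth function $\varphi$ on $B(p_l,r'/\eps)$ with
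\begin{equation}\label{potential}
\ddbar\varphi=2r'^{-2}\omega_l,\qquad |\varphi-r'^{-2}d(p_l,\cdot)^2|\leq\eps .
\end{equation}
\item For every $\eps>0$ there is $\delta>0$ with the following property. Suppose that a ball $B(x,\delta^{-1})$ in a complete K\"ahler manifold has $\Ric\geq-\delta\omega$ and at least $1-\delta$ times the Euclidean volume. Then some simply connected domain in this ball contains $B(x,\eps^{-1})$ and carries a function $\varphi'$ with $\ddbar\varphi'=2\omega$ and $|\varphi'-d(x,\cdot)^2|\leq\eps$.
\end{enumerate}
\end{proposition}

Item (1) is \cite[Theorem 1.1]{LS1}. In item (2), $\varphi$ is a multiple of $-\log|\sigma|^2$, where $\sigma$ is the peak section of \cite[Proposition 3.1]{LS1}. That result applies because small balls at $p$ are close to metric cones. Item (3) is the holomorphic chart theorem \cite[Theorem 1.4]{LS1}, combined with almost volume rigidity.

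Given $r_i\to0$, we write $B_i(\varrho)=B(p,\varrho r_i)$ and $\mu_i=r_i^{-2n}\mu$. On a cone $C$ with vertex $o$, we write $|x|$ for the distance to $o$, $B_\varrho$ for the ball centered at $o$, and again $\mu$ for the Hausdorff measure. On every tangent cone at $p$ we have $\mu(B_\varrho)=\Theta\pi^n\varrho^{2n}/n!$.

\begin{proposition}\cite{LS2}\label{LS2}
After passing to a subsequence, $(Z,r_i^{-1}d,p)$ converges to a cone $(C,o)$ with the following properties.
\begin{enumerate}
\item $C$ is a normal affine variety of dimension $n$. Its coordinate ring is $R=\bigoplus_{d\geq0}R_d$, where $R_d$ is the space of holomorphic functions which are homogeneous of degree $d$, and $R_0=\mathbb C$. Every holomorphic function on $B_\varrho$ is the locally uniform sum of its homogeneous components.
\item Locally uniform limits of holomorphic functions on $B_i(\varrho)$ are holomorphic on $B_\varrho$.
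\item Every $g\in R$ is a locally uniform limit of holomorphic functions $g_i$ on $B_i(\varrho_i)$, for some $\varrho_i\to\infty$.
\end{enumerate}
\end{proposition}

This is \cite[Theorem 1.1]{LS2} and its proof, where the structure sheaf and the affine embedding are constructed as limits. The passage from the rescaled manifolds to the rescalings of $Z$ is the diagonal argument of \cite[Section 2]{DS2}. A tangent cone will always carry the complex structure given by such a sequence.

\begin{definition}
A sequence $(g_i)$ as in Proposition \ref{LS2}(3) is called a lift of $g$. The holomorphic spectrum of $C$ is the sequence $0=d_1(C)<d_2(C)\leq d_3(C)\leq\cdots$ in which each $d$ appears $\dim R_d$ times. We put
$$V_y=\bigoplus_{d\leq y}R_d,\qquad N(y)=\dim V_y.$$
\end{definition}

We lift a finite dimensional subspace of $R$ by lifting a basis. Holomorphic functions on $Z$ and on $C$ are locally limits of harmonic functions. Hence they are harmonic and satisfy the mean value and gradient estimates
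\begin{equation}\label{mean}
\sup_{B(x,r/2)}(|f|+r|\nabla f|)^2\leq \frac{K}{\mu(B(x,r))}\int_{B(x,r)}|f|^2d\mu
\end{equation}
(cf. \cite{Ji}). So sequences bounded in $L^2$ have locally uniformly convergent subsequences. Harmonicity also implies that the spaces $R_d$ are mutually orthogonal on every sphere centered at $o$.

\section{Analytic tools}

\subsection{Singular values of restriction}

Let $A(r)$ be the Hilbert space of square integrable holomorphic functions on $B(p,r)$, with the averaged norm
$$\|f\|_r^2=\frac1{\mu(B(p,r))}\int_{B(p,r)}|f|^2d\mu .$$
For $s<r$ the restriction $A(r)\to A(s)$ is compact and has norm at most $K$. Let $\tau_1(r,s)\geq\tau_2(r,s)\geq\cdots$ be its singular values, and put
$$\delta_j(r)=-\log_2\tau_j(r,r/2).$$
The product of the first $q$ singular values is the norm of the $q$-th exterior power, so it is submultiplicative. With $L=\lfloor\log_2(r/s)\rfloor$ this gives
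\begin{equation}\label{horn}
-\sum_{j\leq q}\log_2\tau_j(r,s)\geq\sum_{a=0}^{L-1}\sum_{j\leq q}\delta_j(2^{-a}r)-Kq .
\end{equation}

\begin{lemma}\label{singular}
If $r_i$ defines the tangent cone $C$, then $\delta_j(ar_i)\to d_j(C)$, locally uniformly in $a\in(0,\infty)$.
\end{lemma}

\begin{proof}
By scaling it suffices to treat $a=1$. On $C$, the singular values of restriction from $B_1$ to $B_{1/2}$ are $2^{-d_j(C)}$. Lifting a $j$-dimensional subspace of $V_{d_j(C)}$ gives $\limsup\delta_j(r_i)\leq d_j(C)$.

Conversely, suppose that $\|f\|_{r_i/2}\geq\tau\|f\|_{r_i}$ on a $j$-dimensional subspace of $A(r_i)$, where $\tau>0$. An orthonormal basis of this subspace subconverges locally uniformly. The norm on the half ball is continuous under this convergence, and the norm on the whole ball is lower semicontinuous. The limit subspace therefore has dimension $j$ and satisfies the same inequality. Hence $\tau\leq2^{-d_j(C)}$.
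\end{proof}

Let $\Sigma_q\subset\mathbb R^q$ be the set of vectors $(d_1(C),\dots,d_q(C))$, where $C$ runs over the tangent cones at $p$. By Lemma \ref{singular}, it is the set of limit points of the bounded sequence $(\delta_j(2^{-a}))_{j\leq q}$, $a\in\mathbb N$, and the increments of this sequence tend to zero. Hence $\Sigma_q$ is compact and connected.

\begin{definition}
A sequence $r_i\to0$ is good if it defines a tangent cone and if, for some $\eps_i\to0$, the potentials in \eqref{potential} exist with $r'=r_i$ and $\eps=\eps_i$.
\end{definition}

The spectrum of any tangent cone is also the spectrum of a cone defined by a good sequence. Indeed, by Lemma \ref{singular} we can let $\eps_i\to0$ so slowly that $\delta_j(r_i')\to d_j(C)$ for all $j$ and all choices of $r_i'\in[r_i/K(\eps_i),r_i]$. We then apply Proposition \ref{LS1}(2).

\subsection{$L^2$-estimates}\label{L2}

Fix a good sequence and $\varrho\geq1$, and let $i$ be large. We give $M_l$ the metric $\omega=r_i^{-2}\omega_l$, for those $l$ for which $\varphi$ exists. Then $\Ric\geq-r_i^2\omega$, and
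$$\Omega_\varrho=\{\varphi<(\varrho+\tfrac12)^2\}\cap B(p_l,\varrho+1)$$
is a Stein domain containing $B(p_l,\varrho)$. On it we have H\"ormander's estimate in the form of \cite{De}. If $\gamma=\Ric+\ddbar\Phi>0$ and $\alpha$ is a $\dbar$-closed $(0,1)$-form, then $\dbar u=\alpha$ has a solution with
$$\int|u|^2e^{-\Phi}\omega^n\leq\int|\alpha|_\gamma^2e^{-\Phi}\omega^n.$$

As a first consequence, every holomorphic function $f$ on $B_i(\varrho+3)$ is the uniform limit, as $l\to\infty$, of holomorphic functions on $\Omega_\varrho$. To see this, extend $f$ locally to the ambient projective space and restrict the extensions to $M_l$. Patch them by a uniformly Lipschitz partition of unity. The result has $\dbar$ tending to zero, and we correct it on $\Omega_{\varrho+1}$ using $\Phi=\varphi$.

The next lemma is Berndtsson's theorem \cite{Be1}.

\begin{lemma}\label{convex}
Let $u_t$, $t\in\mathbb R$, be smooth functions near $\overline{\Omega}_\varrho$ such that $(\zeta,x)\mapsto u_{\operatorname{Re}\zeta}(x)$ is smooth and plurisubharmonic. Then the logarithm of
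$$I(t)=\inf\Big\{\int_{\Omega_\varrho}|f|^2e^{-u_t-r_i^2\varphi}\omega^n:\ f\text{ holomorphic},\ f(p_l)=1\Big\}$$
is concave in $t$.
\end{lemma}

\begin{proof}
We recall the argument of Guan-Zhou, which works on Stein manifolds. View functions as $n$-forms with values in the anticanonical bundle. The weight then has semipositive curvature, because $\Ric+r_i^2\ddbar\varphi\geq0$. Let $D$ be a disc centered at $t$. By the optimal extension theorem \cite{GZ}, the minimizer for $I(t)$ extends to a holomorphic function $F$ on $D\times\Omega_\varrho$ such that the average over $\zeta\in D$ of the squared weighted norm of $F(\zeta,\cdot)$ is at most $I(t)$. This squared norm is at least $|F(\zeta,p_l)|^2I(\operatorname{Re}\zeta)$. Jensen's inequality and the subharmonicity of $\log|F(\cdot,p_l)|$ now show that $\log I(\operatorname{Re}\zeta)$ is superharmonic.
\end{proof}

\subsection{The Bergman kernel of a tangent cone}

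Let $C$ be defined by a good sequence. We give $R$ the norm
$$\|g\|^2=\pi^{-n}\int_C|g|^2e^{-|x|^2}d\mu,$$
and we put $\beta(x)=e^{-|x|^2}\sum_j|g_j(x)|^2$ for an orthonormal basis $(g_j)$ of $R$. Equivalently, $\beta(x)$ is the supremum of $|g(x)|^2e^{-|x|^2}$ over $\|g\|=1$. For $k>0$ consider the probability measure
$$d\nu_k=\frac{e^{-|x|^2/k}\,d\mu}{\Theta(\pi k)^n}.$$

\begin{lemma}\label{bergman}
There is a constant $K_1$, independent of $C$, with $\beta\leq K_1$. Moreover $\int_C|\beta-1|\,d\nu_k\to0$ as $k\to\infty$, uniformly in $C$.
\end{lemma}

\begin{proof}
We argue on the rescaled manifolds $M_l$, letting $l\to\infty$ and then $i\to\infty$. Under these limits $\varphi\to|x|^2$, and every element of $R$ is a limit of holomorphic functions $h$. Since $\Delta\varphi=4n$, the function $w=|h|e^{-\varphi/2}$ satisfies $\Delta w\geq-2nw$. Unit balls in $C$ have at least $\Theta$ times the Euclidean volume. So Moser iteration gives $\beta\leq K_1$.

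We claim that for every $\eps>0$ there is $\delta>0$, independent of $C$, such that $|\beta(x)-1|\leq\eps$ whenever $B(x,\delta^{-1})$ has at least $1-\delta$ times the Euclidean volume. Fix a large $A$ and let $x'\in M_l$ approximate $x$. For small $\delta$, Proposition \ref{LS1}(3) gives a potential $\varphi'$ on $B(x',A)$ which is as close as we like to $d(x',\cdot)^2$. It also gives $\varphi-\varphi'=2\operatorname{Re}H$ with $H$ holomorphic.

For holomorphic $h$, the function $f=he^{-H}$ is harmonic and $|h|^2e^{-\varphi}=|f|^2e^{-\varphi'}$. Harmonic functions on a Euclidean ball of large radius $A$ satisfy
$$|f(0)|^2\leq(1+\eps/4)\pi^{-n}\int_{|z|<A}|f|^2e^{-|z|^2}.$$
By compactness the same holds on $B(x',A)$, with $\eps/2$ in place of $\eps/4$, when $\delta$ is small. This gives $\beta(x)\leq1+\eps$.

For the lower bound, let $\chi$ be a cutoff function supported in $B(x',A)$ and equal to $1$ on $B(x',A-1)$. With the weight $e^{-\varphi}$, the squared $L^2$ norm of $\dbar(\chi e^H)$ is at most $KA^{2n}e^{-(A-1)^2}$. Solve $\dbar u=\dbar(\chi e^H)$ on $\Omega_\varrho$ for large $\varrho$. Then $u$ has small norm. It is holomorphic near $x'$, so $|u|e^{-\varphi/2}$ is small at $x'$. Letting $l$, $i$ and $\varrho$ tend to infinity in turn, we obtain from $\chi e^H-u$ a holomorphic function $g$ on $C$ such that both $\|g\|$ and $|g(x)|^2e^{-|x|^2}$ are controlled:
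$$\|g\|^2\leq1+\eps/4,\qquad |g(x)|^2e^{-|x|^2}\geq1-\eps/4.$$
Truncating the homogeneous expansion of $g$ proves the claim.

Finally fix $\delta$. The proportion of $B_\varrho$ on which the volume condition fails tends to zero as $\varrho\to\infty$, uniformly in $C$. After rescaling $B_\varrho$ to unit size, this follows from the quantitative stratification of \cite{CN}. The lemma follows.
\end{proof}

By homogeneity,
\begin{equation}\label{toeplitz}
\pi^{-n}\int_C|g|^2e^{-(1+1/k)|x|^2}d\mu=\langle Q_kg,g\rangle,\qquad Q_k|_{R_d}=(1+1/k)^{-d-n}.
\end{equation}
Summing over a basis gives $\operatorname{Tr}Q_k=\Theta k^n\int\beta\,d\nu_k$. Hence
\begin{equation}\label{hilbert}
\lim_{t\to0}t^n\sum_je^{-td_j(C)}=\Theta,
\end{equation}
uniformly in $C$. This statement involves only the spectrum, so it holds for all tangent cones at $p$.

For any tangent cones $C_a$ and any $k_a\to\infty$, the measures $k_a^{-n}\sum_j\delta_{d_j(C_a)/k_a}$ therefore have Laplace transforms converging to $\Theta t^{-n}$. So they converge weakly to $\Theta x^{n-1}dx/(n-1)!$. Put
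$$w(q)=(n!\,q/\Theta)^{1/n},\qquad S(q)=\int_0^qw .$$
We obtain a Weyl law which is uniform over all tangent cones at $p$:
\begin{equation}\label{weyl}
N(y)\sim\frac{\Theta y^n}{n!},\qquad d_j(C)\sim w(j),\qquad S(N(y))\sim\frac{n\Theta y^{n+1}}{(n+1)!}.
\end{equation}

\section{Uniqueness of the algebraic tangent cone}

In this section we prove Theorem \ref{main1}. The main step is Proposition \ref{key}, which will also be used for Theorem \ref{main2}.

\subsection{Filtrations on a tangent cone}

Let $C$ be defined by a good sequence $r_i$. A \emph{filtration} of $R$ is a sequence of subspaces $R=F^0\supset F^1\supset\cdots$ with $F^aF^b\subset F^{a+b}$. Its \emph{jumps} on $V_y$ are the numbers $\lambda_1(y)\leq\dots\leq\lambda_{N(y)}(y)$ in $\mathbb Z_{\geq0}\cup\{\infty\}$ determined by
$$\#\{j:\lambda_j(y)\geq a\}=\dim(V_y\cap F^a).$$

\begin{definition}\label{filt}
A filtration is large if for every $\eps>0$ there is $K_\eps$ such that
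$$\sum_{j\leq q}\lambda_j(y)\geq(1-\eps)S(q)-K_\eps\qquad\text{for all }y\text{ and all }q\leq N(y).$$
It is contracting if, for every finite family $g_j\in F^{\lambda_j}$, there are lifts $(g_{j,i})$, numbers $T_i\to\infty$ and sets $E_i\subset B_i(1)$ such that
\begin{align}
\sup_{E_i}|g_{j,i}|&\leq e^{-\lambda_jT_i+o(T_i)},\label{small}\\
\int_{E_i}|f|^2d\mu_i&\geq e^{-2nT_i-o(T_i)}|f(p)|^2\label{mass}
\end{align}
for all holomorphic functions $f$ on $B_i(4)$, with $o(T_i)$ independent of $f$.
\end{definition}

The model is the filtration by vanishing order on $\mathbb C^n$, with $E_i$ a ball of radius $e^{-T_i}$. It is both large and contracting.

\begin{lemma}\label{ding}
Let $F$ be a contracting filtration, and fix $\Lambda>0$. For each integer $k\geq1$, take any finite orthonormal family $g_j\in F^{\lambda_j}$ with $\lambda_j\leq\Lambda k$. Then
$$\limsup_{k\to\infty}\ k^{-n-1}\sum_j\lambda_j\langle Q_kg_j,g_j\rangle\leq n\Theta .$$
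\end{lemma}

\begin{proof}
Fix $k$ and define on $C$
$$u_t=\frac1k\log\Big(\frac1ke^{|x|^2}+\sum_je^{2t\lambda_j}|g_j|^2\Big).$$
We first show that, for $t\geq0$,
\begin{equation}\label{lower}
\int_Ce^{-u_t}d\mu\geq e^{-2nt}(K_1+1)^{-1/k}\,\Theta(\pi k)^n .
\end{equation}

Fix $\varrho\geq4$. Define $u_{t,i}$ on $B_i(\varrho+3)$ by the same formula, using the lifts $g_{j,i}$ and $r_i^{-2}d(p,\cdot)^2$. Put
$$I_i(t)=\inf\Big\{\int_{B_i(\varrho)}|f|^2e^{-u_{t,i}}d\mu_i:\ f\text{ holomorphic},\ f(p)=1\Big\}.$$
On $\Omega_\varrho\subset M_l$ we use the formula once more, with $\varphi$ and holomorphic approximations of the $g_{j,i}$. This weight is the logarithm of a sum of logarithmically plurisubharmonic functions of $(\zeta,x)$, so Lemma \ref{convex} applies to it. We use the concavity at the three times $0\leq t\leq T_i$. At time $t$ we test with $f=1$. At times $0$ and $T_i$ the minimizers subconverge, as $l\to\infty$, to holomorphic functions on $B_i(\varrho)$ which equal $1$ at $p$. By Fatou's lemma,
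\begin{equation}\label{three}
\int_{B_i(\varrho+1)}e^{-u_{t,i}}d\mu_i\geq e^{-o(1)}I_i(0)^{1-t/T_i}I_i(T_i)^{t/T_i}.
\end{equation}
The error $o(1)$ comes from \eqref{potential} and from the factor $e^{-r_i^2\varphi}$, and it tends to zero as $i\to\infty$.

By \eqref{small}, $u_{T_i,i}\leq o(T_i)$ on $E_i$. So \eqref{mass} gives $I_i(T_i)\geq e^{-2nT_i-o(T_i)}$.

Almost minimizers for $I_i(0)$ subconverge to a holomorphic function $f$ on $B_\varrho$ with $f(o)=1$. Lemma \ref{bergman} gives $ku_0\leq|x|^2+\log(K_1+1)$, and $f-1$ is orthogonal to the constants on every sphere. Therefore
$$\liminf_iI_i(0)\geq(K_1+1)^{-1/k}\int_{B_\varrho}e^{-|x|^2/k}d\mu .$$
Letting $i\to\infty$ and then $\varrho\to\infty$ in \eqref{three} proves \eqref{lower}.

Now let $k\to\infty$. The function $u_t$ is convex in $t$, so $u_t\geq u_0+t\dot u_0$, where
$$\dot u_0=\frac2k\,\frac{\sum_j\lambda_j|g_j|^2}{k^{-1}e^{|x|^2}+\sum_j|g_j|^2}\in[0,2\Lambda].$$
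Also $ku_0\geq|x|^2-\log k$. Hence \eqref{lower} gives
$$\int e^{-t\dot u_0}d\nu_k\geq e^{-2nt}\big((K_1+1)k\big)^{-1/k}.$$
The left side is at most $1-t\int\dot u_0\,d\nu_k+2t^2\Lambda^2$. Letting $k\to\infty$ and then $t\to0$, we obtain
$$\limsup_k\int\dot u_0\,d\nu_k\leq2n.$$
Finally,
$$\frac2k\,e^{-|x|^2}\sum_j\lambda_j|g_j|^2\leq\Big(\frac1k+\beta\Big)\dot u_0 .$$
Integrate this against $\nu_k$. By \eqref{toeplitz}, the left side becomes $2\Theta^{-1}k^{-n-1}\sum_j\lambda_j\langle Q_kg_j,g_j\rangle$. By Lemma \ref{bergman}, the right side is at most $2n+o(1)$.
\end{proof}

\begin{proposition}\label{key}
If a filtration $F$ is large and contracting, then $F^m\cap V_d=0$ whenever $m>d$.
\end{proposition}

\begin{proof}
Suppose that $0\neq g\in F^m\cap V_d$. Increasing $d$ slightly, we may assume that $0<d<m$. Choose $\eta\in(0,1)$ with $(1-\eta)m/d>1+\eta$. For large $y$ put $a=\lfloor(1-\eta)y/d\rfloor$. Then
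$$g^aV_{\eta y}\subset V_y\cap F^{am},\qquad am\geq(1+\eta)y .$$
Since $R$ is a domain, at least $N(\eta y)$ of the jumps on $V_y$ are at least $(1+\eta)y$.

Write $N=N(y)$, and let $q\leq N-N(\eta y)$ be the number of the remaining jumps. We have $S(N)-S(q)\leq(N-q)w(N)$ and $w(N)\sim y$. Since $F$ is large,
\begin{align*}
\sum_j\min\{\lambda_j(y),(1+\eta)y\}&\geq S(q)+(N-q)(1+\eta)y-o(y^{n+1})\\
&\geq S(N)+\eta yN(\eta y)-o(y^{n+1}).
\end{align*}
By \eqref{weyl} there is a constant $c>0$, depending only on $\eta$ and $n$, such that for large $y$
\begin{equation}\label{excess}
\sum_j\min\{\lambda_j(y),2y\}\geq(1+c)\frac{n\Theta y^{n+1}}{(n+1)!}.
\end{equation}

Fix a large integer $A$ and put $V=V_{Ak}$. Choose an orthonormal basis $(g_j)$ of $V$ adapted to the flag $V\cap F^a$, $0\leq a\leq2Ak$. Let $\lambda_j$ be the largest $a\leq2Ak$ with $g_j\in F^a$. Denote by $P_y$ and $P^a$ the orthogonal projections onto $V_y$ and $V\cap F^a$. For $y\leq Ak$,
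$$\sum_j\lambda_j\langle P_yg_j,g_j\rangle=\sum_{a=1}^{2Ak}\operatorname{Tr}(P_yP^a)\geq\sum_{a=1}^{2Ak}\dim(V_y\cap F^a)\geq\sum_j\min\{\lambda_j(y),2y\}.$$
Since $(1+1/k)^{-d}\geq e^{-d/k}$, we have on $V$ the operator inequality
$$Q_k\geq(1+1/k)^{-n}\int_0^AP_{xk}\,e^{-x}dx .$$
Together with \eqref{excess} and Fatou's lemma, this gives
$$\liminf_{k\to\infty}k^{-n-1}\sum_j\lambda_j\langle Q_kg_j,g_j\rangle\geq(1+c)\,n\Theta\int_0^A\frac{x^{n+1}e^{-x}}{(n+1)!}\,dx .$$
For large $A$ the right side exceeds $n\Theta$, which contradicts Lemma \ref{ding}.
\end{proof}

\subsection{Decay of holomorphic functions over many scales}

The usual three circle argument controls a function over a bounded range of scales. The next lemma has no such restriction.

\begin{lemma}\label{decay}
Let $C$ be defined by a good sequence $r_i$, and let $s_i/r_i\to0$. If $(g_i)$ is a lift of a nonzero $g\in V_d$ and $\eps>0$, then
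$$\|g_i\|_{s_i}>(s_i/r_i)^{d+\eps}\qquad\text{for all large }i .$$
\end{lemma}

\begin{proof}
Suppose that this fails along a subsequence. Put $T_i=\log(r_i/s_i)$ and $E_i=B(p,s_i/2)$. Let $F^m$ be the set of elements of $R$ which have a lift $(h_i)$ with
$$\sup_{E_i}|h_i|\leq e^{-mT_i+o(T_i)}.$$
This is a filtration. It is contracting, because \eqref{mass} follows from \eqref{mean} and $\mu_i(E_i)\geq K^{-1}e^{-2nT_i}$. Passing to a further subsequence can only enlarge the spaces $F^m$.

We show that $F$ is large along a suitable subsequence. Lift $V_y$, and diagonalize $\|\cdot\|_{s_i}$ with respect to $\|\cdot\|_{r_i}$ on the lifted space. Write the ratios of the two norms on the eigenvectors as $e^{-\alpha_{j,i}T_i}$, with $\alpha_{1,i}\leq\alpha_{2,i}\leq\cdots$. There are only countably many spaces $V_y$. So we may assume that, for each of them, the normalized eigenvectors converge to a basis of $V_y$ and $\alpha_{j,i}\to\alpha_j\in[0,\infty]$.

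By \eqref{mean}, $\lambda_j(y)\geq\alpha_j-1$. By the min-max principle, $e^{-\alpha_{j,i}T_i}\leq\tau_j(r_i,s_i)$. So \eqref{horn} and Lemma \ref{singular} give
$$\sum_{j\leq q}\alpha_j\geq\liminf_{r\to0}\sum_{j\leq q}\delta_j(r)=\min_{C'}\sum_{j\leq q}d_j(C'),$$
where $C'$ runs over the tangent cones at $p$. By the uniformity in \eqref{weyl}, $F$ is large.

Take an integer $a\geq1/\eps$ and put $m=\lfloor a(d+\eps)\rfloor>ad$. By our assumption and \eqref{mean}, the lift $(g_i^a)$ shows that $0\neq g^a\in F^m\cap V_{ad}$. This contradicts Proposition \ref{key}.
\end{proof}

Put $m_j=\liminf_{r\to0}\delta_j(r)$. This is the minimum of $d_j(C)$ over all tangent cones at $p$. A priori, different $j$ could require different cones.

\begin{proposition}\label{minimal}
For every $q$ we have $(m_1,\dots,m_q)\in\Sigma_q$.
\end{proposition}

\begin{proof}
Fix $j$ and $\eps>0$. Choose a good sequence whose cone $C$ has $d_j(C)=m_j$, and lift a $j$-dimensional subspace of $V_{m_j}$. We claim that, for some $i$ and all sufficiently small $s$,
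$$\tau_j(r_i,s)\geq(s/r_i)^{m_j+\eps}.$$
Otherwise we could find $s_i$ with $s_i/r_i\to0$, and elements $g_i$ of the lifted spaces, such that $\|g_i\|_{r_i}=1$ and $\|g_i\|_{s_i}<(s_i/r_i)^{m_j+\eps}$. A subsequence of $(g_i)$ is a lift of a nonzero element of $V_{m_j}$. This contradicts Lemma \ref{decay}.

For $s<r<r_i$ we have $\tau_j(r_i,s)\leq K\tau_j(r,s)$. So there are $r>0$ and $c>0$ such that $\tau_j(r,s)\geq c\,s^{m_j+\eps}$ for all $j\leq q$ and all small $s$. By \eqref{horn},
$$\limsup_{L\to\infty}\frac1L\sum_{a=0}^{L-1}\sum_{j\leq q}\delta_j(2^{-a}r)\leq\sum_{j\leq q}(m_j+\eps).$$
As $\eps$ is arbitrary, $\liminf_{r\to0}\sum_{j\leq q}\delta_j(r)\leq\sum_{j\leq q}m_j$. Along a sequence realizing this lower limit, each $\delta_j$ must converge to $m_j$.
\end{proof}

\subsection{Rigidity of the holomorphic spectrum}

We now show that the point found in Proposition \ref{minimal} is isolated in $\Sigma_q$.

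\begin{lemma}\label{zeros}
There is $D$ such that, on every tangent cone at $p$, the homogeneous functions with degree in $(0,D]$ have no common zero except $o$.
\end{lemma}

\begin{proof}
There is a constant $A$ with the following property. If $r$ is small and $r/2\leq d(p,x)\leq2r$, then some holomorphic function $f$ on $B(p,4r)$ has $f(p)=0$, $f(x)=1$ and $|f|\leq A$. Indeed, a sequence of counterexamples would subconverge to a tangent cone, and we could lift a coordinate function which does not vanish at the limit point.

Hence the same property holds for every point $x$ with $|x|=1$ on every tangent cone. The part of $f$ of degree greater than $D$ has averaged $L^2$ norm at most $2^{-D}A$ on $B_2$. By \eqref{mean}, its modulus at $x$ is less than $1$ if $D$ is large. So some component of $f$ with degree in $(0,D]$ is nonzero at $x$.
\end{proof}

\begin{lemma}\label{bezout}
Let $g_1,\dots,g_q\in R$ be nonzero homogeneous functions of degrees $w_1,\dots,w_q>0$ whose only common zero is $o$. For each $a$ there are integers $n_J\geq0$, indexed by $J=(j_2,\dots,j_n)\in\{1,\dots,q\}^{n-1}$, such that
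$$\Theta=\sum_J\frac{n_J}{w_aw_{j_2}\cdots w_{j_n}} .$$
\end{lemma}

\begin{proof}
For a finitely generated graded module $P$, put $H_P(t)=\sum_d\dim P_d\,e^{-td}$. Let $Y\subset C$ be an irreducible homogeneous subvariety of dimension $k\geq1$, with coordinate ring $P$. Some $g_j$ is nonzero in $P$, and then
$$(1-e^{-tw_j})H_P=H_{P/g_jP}.$$
The module $P/g_jP$ has a finite filtration whose quotients are shifts of coordinate rings of irreducible homogeneous subvarieties of dimension at most $k-1$. For $Y=\{o\}$ we have $H_P=1$. By induction on $k$, the limit of $t^kH_P(t)$ as $t\to0$ exists and is $1/w_j$ times a sum of reciprocals of products of $k-1$ of the degrees. Apply this to $Y=C$ with $j=a$, and use \eqref{hilbert}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main1}(1):}
By \eqref{weyl}, for all large $q$ we have $d_q(C)>D$ on every tangent cone. Fix such a $q$, and put $m=(m_1,\dots,m_q)\in\Sigma_q$. Note that $m_j>0$ for $j\geq2$, since $m$ comes from a cone.

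Suppose that $m$ is not isolated in $\Sigma_q$. Then there are tangent cones $C_k$ with $d_j(C_k)\to m_j$ for all $j\leq q$, and with $d_a(C_k)>m_a$ for a fixed $a\geq2$. By Lemma \ref{zeros}, we can apply Lemma \ref{bezout} to independent homogeneous functions on $C_k$ of degrees $d_2(C_k),\dots,d_q(C_k)$. This gives
$$\Theta=\sum_J\frac{n_{J,k}}{d_a(C_k)\,d_{j_2}(C_k)\cdots d_{j_n}(C_k)} .$$
The integers $n_{J,k}$ are bounded, so along a subsequence they do not depend on $k$. Letting $k\to\infty$, we obtain
$$\Theta=\sum_J\frac{n_J}{m_am_{j_2}\cdots m_{j_n}} .$$
But $d_j(C_k)\geq m_j$ for all $j$, with strict inequality for $j=a$. So the first sum is strictly smaller than the second, which is absurd.

Hence $m$ is isolated. Since $\Sigma_q$ is connected, $\Sigma_q=\{m\}$ for all large $q$. \qed

\subsection{Vanishing order and the algebraic tangent cone}

The rest of the proof of Theorem \ref{main1} follows \cite[Section 3]{DS2}. We include it to show that the Einstein condition is not needed. Let $\cS$ be the set of degrees occurring in the common spectrum, and write $\cO=\cO_{Z,p}$. For $f\neq0$ put
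$$\mathcal N_r(f)=\log_2\big(\|f\|_r/\|f\|_{r/2}\big).$$

\begin{lemma}\label{3circle}
For every positive $\gamma\notin\cS$ there is $r_\gamma>0$ such that, if $r\leq r_\gamma$ and $f\in A(r)$ has $\mathcal N_r(f)\leq\gamma$, then $\mathcal N_{r/2}(f)<\gamma$.
\end{lemma}

\begin{proof}
Otherwise, after normalizing and passing to a tangent cone, we find a holomorphic function $f=\sum f_d$ on $B_1$ whose averaged norms satisfy $\|f\|_{1/2}=1$, $\|f\|_1\leq2^\gamma$ and $\|f\|_{1/4}\leq2^{-\gamma}$. Then
$$2\geq4^{-\gamma}\|f\|_1^2+4^\gamma\|f\|_{1/4}^2=\sum_d\|f_d\|_{1/2}^2\,(4^{d-\gamma}+4^{\gamma-d})>2,$$
a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main1}(2):}
By Lemma \ref{3circle}, $\mathcal N_{2^{-a}}(f)$ has a limit $v(f)\in[0,\infty]$. By \eqref{mean}, this is the limit defining $v_p(f)$.

Suppose that $v(f)$ is finite, and let $r_i$ define a tangent cone. Then a subsequence of $f/\|f\|_{r_i}$ is a lift of a nonzero function which is homogeneous of degree $v(f)$. In particular $v(f)\in\cS$. Since $R$ is a domain, $v(fg)=v(f)+v(g)$. Clearly $v(f+g)\geq\min\{v(f),v(g)\}$, and $v\geq m_2>0$ on $\fm_p$. So $I_\gamma=\{v\geq\gamma\}$ is an ideal.

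Fix a positive $\gamma\notin\cS$ and a tangent cone, and let $V_{\gamma,i}$ be the lifts of $V_\gamma$. We claim that for large $i$
\begin{equation}\label{split}
\cO=V_{\gamma,i}\oplus I_\gamma .
\end{equation}
Nonzero elements of $V_{\gamma,i}$ have $\mathcal N_{r_i}<\gamma$. By Lemma \ref{3circle} they have $v<\gamma$, so the sum is direct. Conversely, let $U\subset\cO$ be a finite dimensional subspace with $U\cap I_\gamma=0$. Every nonzero $f\in U$ has $\mathcal N_r(f)<\gamma$ at some dyadic $r\leq r_\gamma$. This condition is open in $f$ and persists at smaller dyadic scales. By compactness it holds on all of $U\setminus\{0\}$ for all small dyadic $r$. Lemma \ref{singular} then gives $\dim U\leq N(\gamma)$, and \eqref{split} follows.

Thus $\dim\cO/I_\gamma=N(\gamma)\sim\Theta\gamma^n/n!$. The prime ideal $\mathfrak p=\{v=\infty\}$ satisfies $\mathfrak p+\fm_p^{\lceil\gamma/m_2\rceil}\subset I_\gamma$. Hence $\cO/\mathfrak p$ has dimension $n$. As $\cO$ is a domain of dimension $n$, we conclude that $\mathfrak p=0$. \qed

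\medskip

\noindent\textbf{Proof of Theorem \ref{main1}(3):}
Let $G=\bigoplus_dG_d$, with $G_d=I_d/\{v>d\}$, be the graded ring of $v$. By \eqref{split}, $\dim G_d=\dim R_d$. Fix a tangent cone $C$, defined by $r_i$.

By Lemma \ref{3circle}, a nonzero $f\in I_\gamma$ with $\gamma\notin\cS$ has $\mathcal N_r(f)>\gamma$ at all scales $r\leq r_\gamma$ at which it is defined. This gives the following fact.
\begin{itemize}
\item[$(*)$] If $g$ has a lift in $I_\gamma$, then $g$ has no component of degree less than $\gamma$.
\end{itemize}
Now let $(g_i)$ be a lift of $g\in R$, and write $g_i=a_i+b_i$ according to \eqref{split}. If $\|a_i\|_{r_i}$ were unbounded, we could divide by it and pass to the limit to contradict $(*)$. So $(a_i)$ is bounded, and $(*)$ shows that it is a lift of the component of $g$ in $V_\gamma$.

In particular every $g\in R_d$ has a lift in $I_d$. Choosing such lifts linearly, we obtain maps $\iota_i:R_d\to G_d$. For large $i$ they are injective by $(*)$, and hence bijective. We use these lifts to define the spaces $V_{\gamma,i}$. Applying the previous paragraph to a product of lifts, with $\gamma$ slightly larger than its degree, we find that
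\begin{equation}\label{product}
\iota_i^{-1}(\iota_ig\cdot\iota_ih)\longrightarrow gh\qquad\text{for all homogeneous }g,h\in R .
\end{equation}

Suppose that $R$ is generated in degrees at most $D'$, and let $d>D'$. Then $R_d$ is spanned by products of elements of smaller degrees. By \eqref{product}, with $i$ large depending on $d$, the same is true of $G_d$. Hence $G$ is generated in degrees at most $D'$. Put $W_p=\operatorname{Spec}G$.

A homogeneous basis of $\bigoplus_{0<d\leq D'}R_d$ embeds $C$ in a weighted affine space $\mathbb C^N$. Its image under $\iota_i$ embeds $W_p$ in the same space. These embeddings of $W_p$ differ by linear maps preserving the weights. By \eqref{product} and the equality of Hilbert functions, their ideals converge in every degree to the ideal of $C$. So $C$ lies in the closure of the orbit of $W_p$ in the multigraded Hilbert scheme \cite{HS}. This is the asserted flat equivariant degeneration. Normality is open in flat families, so $W_p$ is normal at its vertex, and hence everywhere. \qed

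\section{The volume density and the volume measure}

In this section we prove Theorems \ref{main2} and \ref{main3}. We apply Proposition \ref{key} again, with sublevel sets of an ideal in place of small balls. The role of the mean value inequality is played by the following lemma, whose proof is a standard argument with $L^2$-estimates.

\begin{lemma}\label{sublevel}
Let $\fa=(b_1,\dots,b_N)$ be $\fm_p$-primary, let $c>c_\mu(\fa)$, and let $r_i$ be a good sequence. If $i$ is large, then for all sufficiently large $T$ and all holomorphic $f$ on $B_i(4)$,
$$\int_{B_i(1)\cap\{|b|<e^{-T}\}}|f|^2d\mu_i\geq e^{-2cT}|f(p)|^2 .$$
\end{lemma}

\begin{proof}
Fix $i$ so large that $b$ is defined on $B_i(5)$ and vanishes there only at $p$. Choose $c'>c_\mu(\fa)$ and $\eps>0$ with $c'+\eps<c$. In this proof, constants may depend on these choices but not on $T$, $f$, $l$ or the parameter $\delta$ below.

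Suppose that $T$ is large and that the inequality fails for some $f$ with $f(p)=1$. Approximate $f$ and $b$ by holomorphic functions on $\Omega_1\subset M_l$, denoted by the same letters. Let $\chi=\chi_0(e^{2T}|b|^2)$, where $\chi_0=1$ on $[0,\frac14]$ and $\chi_0=0$ on $[\frac12,\infty)$. For $0<\delta<1$, use the weight
$$\Phi=c'\log(|b|^2+\delta)+\eps\log(|b|^2+e^{-2T})+\varphi .$$
On the support of $\dbar\chi$ we have
$$\ddbar\log(|b|^2+e^{-2T})\geq\tfrac14e^{2T}\sum_j\sqrt{-1}\,db_j\wedge d\bar b_j\geq K^{-1}\sqrt{-1}\,\partial\chi\wedge\dbar\chi ,$$
and also $e^{-\Phi}\leq Ke^{2(c'+\eps)T}$. So for large $l$ there is a solution of $\dbar u=f\dbar\chi$ with
$$\int_{\Omega_1}|u|^2e^{-\Phi}\omega^n\leq Ke^{2(c'+\eps-c)T}.$$

Let $l\to\infty$ and then $\delta\to0$. The holomorphic functions $\chi f-u$ subconverge to a holomorphic function $h$ on $B_i(1)$ with
$$\int_{B_i(1)}|h|^2d\mu_i\leq Ke^{2(c'+\eps-c)T}.$$
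Moreover $|f-h|^2|b|^{-2c'}$ is integrable near $p$. Since $c'>c_\mu(\fa)$, this forces $h(p)=f(p)=1$. For large $T$ this contradicts \eqref{mean}.
\end{proof}

\begin{proposition}\label{contain}
If a graded sequence $\fa_\bullet$ of $\fm_p$-primary ideals satisfies \eqref{extremal}, then $\fa_m\subset I_m$ for all $m$.
\end{proposition}

\begin{proof}
Fix a nonzero $f\in\fa_m$. Choose a good sequence along which $f/\|f\|_{r_i}$ is a lift of a nonzero $g\in R_{v_p(f)}$. Let $F^0=R$, and for $a\geq1$ let $F^a$ be the set of elements of $R$ which have a lift whose germs at $p$ lie in $\fa_a$. This is a filtration, and $g\in F^m$.

The elements of $V_y$ whose $i$-th lift lies in $\fa_a$ form a subspace of codimension at most $\dim\cO/\fa_a$. Passing to a diagonal subsequence, we may assume that these subspaces converge for all $y$ and $a$. Their limits lie in $F^a$. Therefore
$$\#\{j:\lambda_j(y)<a\}\leq\dim\cO/\fa_a\leq(1+o(1))\,\Theta a^n/n! .$$
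This gives $\lambda_j(y)\geq(1-o(1))w(j)$, uniformly in $y$. So $F$ is large.

To see that $F$ is contracting, take finitely many $g_j\in F^{\lambda_j}$, with lifts $g_{j,i}\in\fa_{\lambda_j}$. Let $k$ be a common multiple of the nonzero $\lambda_j$, and let $b$ be a system of generators of $\fa_k$. Since $\fa_{\lambda_j}^{k/\lambda_j}\subset\fa_k$ for $\lambda_j>0$, we have
$$|g_{j,i}|\leq K_i|b|^{\lambda_j/k}$$
on a neighbourhood of $p$ which depends on $i$. Put $E_i=B_i(1)\cap\{|b|<e^{-kT_i}\}$. If $T_i$ tends to infinity fast enough, then \eqref{small} holds. So does \eqref{mass}, by Lemma \ref{sublevel} with $c=(n+1/i)/k>c_\mu(\fa_k)$.

Proposition \ref{key} now gives $m\leq v_p(f)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main2}:}
We have seen that $\mult(I_\bullet)=\Theta$. For every $\eps>0$, generators of $I_m$ are bounded by $d(p,\cdot)^{m-\eps}$ near $p$. Since $\mu(B(p,r))\geq K^{-1}r^{2n}$, it follows that $c_\mu(I_m)\leq n/m$. Thus $I_\bullet$ satisfies \eqref{extremal}. By Proposition \ref{contain} it is the largest sequence which does so.

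By \cite[Theorem 3.8]{LM}, $e(I_m)/m^n\to\mult(I_\bullet)=\Theta$. So the infimum in \eqref{formula} is at most $n^n\Theta$.

Suppose that $c_\mu(\fa)^ne(\fa)<n^n\Theta$ for some $\fa$. Choose $\gamma>c_\mu(\fa)/n$ with $\gamma^ne(\fa)<\Theta$, and put $\fa_m=\fa^{\lceil\gamma m\rceil}$. This graded sequence satisfies \eqref{extremal} and has $\mult(\fa_\bullet)<\Theta$. But Proposition \ref{contain} gives $\mult(\fa_\bullet)\geq\mult(I_\bullet)=\Theta$. This contradiction proves \eqref{formula}. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{main3}:}
It suffices to realize $X$ as a polarized limit space whose measure is a constant multiple of $\mu$. The construction is well known (cf. \cite{GSS}).

Let $\theta$ be a K\"ahler form which is the curvature of a line bundle $L$. We may take $dV=\theta^n$, because a bounded factor does not change $c_\mu$. By the openness theorem \cite{Be2}, $e^{-\psi}\in L^{1+\eps}$ for some $\eps>0$. By \cite{BK} there are smooth functions $\psi_l$ decreasing to $\psi$ with $\ddbar\psi_l\geq-K\theta$. By Yau's theorem \cite{Y} we can solve
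$$\omega_l^n=c_le^{-\psi_l}\theta^n,\qquad\omega_l=\theta+\ddbar\phi_l,\qquad\sup\phi_l=0 .$$
The constants $c_l$ converge to some $c>0$, and the functions $\phi_l$ are uniformly bounded by \cite{Ko}.

We have $\Ric(\omega_l)\geq-K\theta$, so the Chern-Lu inequality gives
$$\Delta_{\omega_l}\log\operatorname{tr}_{\omega_l}\theta\geq-K\operatorname{tr}_{\omega_l}\theta.$$
The maximum principle, applied to $\log\operatorname{tr}_{\omega_l}\theta-(K+1)\phi_l$, yields $\theta\leq K'\omega_l$. Hence $\Ric(\omega_l)\geq-KK'\omega_l$. The diameters are bounded by \cite{GPSS}. After multiplying the metrics by a fixed integer, a subsequence converges to a polarized limit space $Z$.

For fixed $k$, the $L^2$ inner products on $H^0(X,L^k)$ are uniformly equivalent. Indeed $\phi_l$ is bounded and $e^{-\psi_1}\leq e^{-\psi_l}\leq e^{-\psi}$. So the embeddings in Proposition \ref{LS1}(1) subconverge to an embedding of $X$, which identifies $Z$ with $X$. By volume convergence, the measure of $Z$ is then a constant multiple of $\lim\omega_l^n=c\,e^{-\psi}\theta^n$. Theorems \ref{main1} and \ref{main2} complete the proof. \qed

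\end{document}
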